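\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\title{Lamplighter groups, random walls, and exact compression exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $L^1$-compression of a wreath product is given by
$$\alpha_1(G\wr H)=\min(\alpha_1(G),\alpha_1(H))\ \text{ for all finitely generated groups $G,H$.}$$
More precisely, a wreath product multiplies the $L^1$-distortion at scale $R$ by at most $O(\log^2R)$, and this factor is attained by $\Z\wr(\Z\wr\Z)$. We also determine the $L^p$-compression of every wreath product of finitely generated groups for $1\le p\le2$. When $G$ is non-trivial and $H$ is not virtually cyclic, it equals $\min(\alpha_p(G),\alpha_p(H),1/p)$, and the same formula holds for equivariant compressions. For $p>2$, the analogous formula fails for wreath products of graphs.
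\end{abstract}

\tableofcontents

\section{Introduction}

An element of the \emph{wreath product} $G\wr H$ of two groups is a finitely supported colouring of $H$ by elements of $G$, together with a position in $H$. To compute its word length, one has to find a shortest route through the support of the colouring. So embedding $G\wr H$ in a Banach space requires us to estimate travelling salesman tours in $H$ by a norm. In this article, we determine how much is lost in doing so when the target is an $L^p$-space with $1\le p\le 2$.

Our graphs are connected and countable, but not necessarily locally finite. Finitely generated groups are identified with their Cayley graphs.

\begin{definition}
A Lipschitz map $F$ from a graph $X$ to a normed space has \emph{compression $\ge\alpha$} if there exists $\kappa>0$ such that $\|F(x)-F(y)\|\ge\kappa\, d(x,y)^\alpha$ for all distinct $x,y$. The \emph{$L^p$-compression} $\alpha_p(X)$ is the supremum of the $\alpha\in[0,1]$ achieved by maps to $L^p$-spaces. If $X$ is a group, allowing only orbit maps of affine isometric actions defines the \emph{equivariant compression} $\alpha_p^\#(X)$.
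\end{definition}

\begin{definition}
Let $G,H$ be graphs and $o\in G$ a basepoint. Denote by $G^{(H)}$ the set of maps $H\to G$ that equal $o$ outside a finite set. The graph $G\wr H$ has vertex set $G^{(H)}\times H$. From $(c,h)$, an edge either replaces $h$ by a neighbour or replaces $c(h)$ by a neighbour.
\end{definition}

Using diadem products of median spaces, Genevois \cite[Theorem 1.5]{Gen} obtained $\alpha_1(G\wr H)\ge\min(\alpha_1(G),\alpha_1(H))/2$ for graphs with $H$ uniformly locally finite. For arbitrary finitely generated groups, the best estimate we know of is due to Li \cite[Theorem 1.1]{Li}:
$$\alpha_p(G\wr H)\ge\max\left(\frac1p,\frac12\right)\cdot\min\left(\alpha_1(G),\frac{\alpha_1(H)}{1+\alpha_1(H)}\right).$$
Neither bound ever exceeds $1/2$. Exact values are known for particular bases, notably free groups \cite{CSV} and groups of polynomial growth \cite{NP11}. Our first result is that, in $L^1$, the exponent never drops.

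\begin{thm}\label{thm:One}
For all graphs $G,H$, we have $\alpha_1(G\wr H)=\min(\alpha_1(G),\alpha_1(H))$.
\end{thm}

Some loss is nevertheless unavoidable. Antonelli, Caputo, Cavallucci, Nalon, Naor and Wald \cite{Planar} recently proved that $\Z_2\wr\Z^2$ has no biLipschitz embedding in $L^1$, by showing that the distortion of $\Z_2\wr\Z_n^2$ has order $\log n$. To measure the loss in general, let $D_X(R)$ be the infimum of the $D\ge1$ for which some $1$-Lipschitz map $F$ from $X$ to an $L^1$-space satisfies
$$\|F(x)-F(y)\|\ge d(x,y)/D\quad\text{whenever } d(x,y)\le R.$$

\begin{thm}\label{thm:Log}
For all graphs $G,H$ and every $R\ge1$,
$$D_{G\wr H}(R)\le\max\big(D_G(R),\ 16\log_2^2(2R)\,D_H(R)\big).$$
Conversely, there exists $\kappa>0$ such that $D_{G\wr(\Z\wr\Z)}(R)\ge\kappa\log^2R$ for every $R\geq 1$ and every graph $G$ with at least one edge.
\end{thm}

Since $\Z\wr\Z$ biLipschitz embeds in $L^1$ \cite{NP08}, the factor $\log^2R$ is optimal. In particular, $D_X(R)$ has order exactly $\log^2R$ for $X=\Z_2\wr(\Z\wr\Z)$ and for $X=\Z\wr(\Z\wr\Z)$.

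Next, we turn to other values of $p$, including the Hilbertian case.

\begin{thm}\label{thm:Lp}
Let $1\le p\le2$, and let $G,H$ be finitely generated groups with $G$ non-trivial and $H$ not virtually cyclic. Then
$$\alpha_p(G\wr H)=\min\Big(\alpha_p(G),\alpha_p(H),\frac1p\Big)\quad\text{and}\quad\alpha_p^\#(G\wr H)=\min\Big(\alpha^\#_p(G),\alpha^\#_p(H),\frac1p\Big).$$
\end{thm}

The case where $H$ has polynomial growth is the subject of \cite{NP11}. As an application, set $W_1=\Z\wr\Z$ and $W_{k+1}=\Z\wr W_k$. Li proved that $\alpha_1(W_k)\ge1/k$ and $\alpha_2(W_2)\ge1/4$, and asked whether $\inf_k\alpha_1(W_k)$ is positive \cite[Remark 1.1]{Li}.

\begin{cor}\label{cor:Iterated}
For all $k\ge2$ and $p\ge1$, we have $\alpha_p(W_k)=\max(1/p,1/2)$.
\end{cor}

Virtually cyclic bases behave differently. If $H$ is finite, then $G\wr H$ is commensurable to a power of $G$, so $\alpha_p(G\wr H)=\alpha_p(G)$. If $G$ is finite and $H$ is virtually $\Z$, then $\alpha_p(G\wr H)=1$ \cite{Tes}. The next statement covers the remaining case. Brieussel and Zheng \cite{BZ} proved the same formula for the equivariant compression of $G\wr\Z$, and hence for the ordinary compression when $G$ is amenable. The lower bound is due to Naor and Peres \cite{NP08}.

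\begin{thm}\label{thm:Cyclic}
Let $1<p\le2$, let $G$ be an infinite finitely generated group, and let $H$ be virtually $\Z$. With $\alpha=\alpha_p(G)$, we have
$$\alpha_p(G\wr H)=\min\left(\alpha,\ \frac{\alpha}{\alpha+1-1/p}\right).$$
\end{thm}

Finally, let $p>2$. Under the assumptions on $G,H$ of Theorem \ref{thm:Lp}, our arguments give
\begin{equation}\label{eq:Large}
\min(\alpha_2(G),\alpha_2(H),1/2)\le\alpha_p(G\wr H)\le\min(\alpha_p(G),\alpha_p(H),1/2).
\end{equation}
We do not know whether the second inequality is always an equality for groups. However, our proof of the first formula in Theorem \ref{thm:Lp} allows $G$ to be any graph with an edge, and in this generality the range $p\le2$ cannot be enlarged.

\begin{thm}\label{thm:Failure}
For every $p>2$, there exists a (non-locally finite) graph $G$ such that $\alpha_p(G)=1=\alpha_p(\Z)$ but
$$\alpha_p(G\wr\mathbb F_2)\le\frac p{3p-2}<\frac12=\alpha_p(\Z\wr\mathbb F_2).$$
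\end{thm}

\paragraph{Sources of the ideas.} The lifting in Section \ref{section:Lifting} is a weighted form of the lifting of walls of Cornulier, Stalder and Valette \cite{CSV}, also used in \cite{Li}. Weighted and multiscale constructions appear in \cite{Tes,NP08,NP11}, and random trees are used for finite bases in \cite{BMSZ}. The random objects that we lift are adapted from locality-sensitive hashing \cite{IM,DIIM}. For the lower bound in Theorem \ref{thm:Log}, we reduce to Walsh functions as in \cite{Planar}. The random geodesic used there is inspired by the lower bound for online Steiner trees \cite{IW} and by its application to submodular functions \cite{BBLM}. Such an argument accounts for one logarithm, and we obtain the second from hypercontractivity.

\section{Warm up}

This section only serves as motivation. Consider the element of $\Z_2\wr\Z^2$ whose lamps are lit on a grid $A$ of mesh $\sqrt n$ in a square of side $n$. The diadem product records the number of lit lamps and the number of hyperplanes of $\Z^2$ that cross $A$. Both have order $n$, whereas a tour of $A$ has length of order $n^{3/2}$. The reason for the discrepancy is that a hyperplane is counted once, however often the tour must cross it.

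Now keep each hyperplane independently with a small probability $t$. The retained hyperplanes cut $\Z^2$ into cells. Consider
$$\frac1t\cdot\E\big[\#\{\text{cells meeting }A\}-1\big].$$
A path changes cell with probability $t$ at each step, so this quantity is at most the length of any tour of $A$. For $t=1/\sqrt n$, a positive proportion of the points of $A$ lie in distinct cells, and we recover $n^{3/2}$.

The same idea works in an arbitrary $L^1$-space. To isolate $N$ points at mutual distances $\ge r$, we take $t$ of order $(\log N)/r$, which costs one logarithm. Since $r$ is not known in advance, we average over all scales, which costs another.

\section{Lifting functions to wreath products}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$ that may depend on $p$ and on the maps fixed at the start of an argument, but not on points or scales. Direct sums of $L^p$-spaces are $\ell^p$-sums, and maps are translated so as to vanish at a base vertex before being summed.

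\subsection{Preliminaries on tours}

Fix two graphs $G,H$. For vertices $x=(c,h)$ and $x'=(c',h')$ of $G\wr H$, let $c\Delta c'$ be the set where $c$ and $c'$ differ, and set
$$A(x,x')=(c\Delta c')\cup\{h,h'\},\qquad\Sigma(x,x')=\sum_{z\in H}d(c(z),c'(z)).$$
Let $T(x,x')$ be the minimal length of a path in $H$ from $h$ to $h'$ that visits $A(x,x')$. We drop $(x,x')$ from the notation when it is clear. Then
$$d(x,x')=T+\Sigma,\qquad|A|\le T+1,\qquad\operatorname{diam}A\le T.$$
In particular, $G$ and $H$ embed isometrically in $G\wr H$. For $j\ge0$, let $B_j$ be a maximal subset of $A$ that contains $h$ and whose points are at mutual distances $\ge2^j$. Thus $B_0=A$, and $B_j=\{h\}$ when $2^j>T$.

\begin{lemma}\label{lem:Nets}
We have $T\le4\sum_{j\ge0}2^j(|B_j|-1)$.
\end{lemma}

\begin{proof}
For every $j$, join each point of $B_j\setminus\{h\}$ to $B_{j+1}$ by a path of length $<2^{j+1}$. By descending induction on $j$, the union of $\{h\}$ and of these paths is connected. It contains $A$ and has at most $\sum_j2^{j+1}(|B_j|-1)$ edges. A spanning tree of it can be explored from $h$ to $h'$ using each edge at most twice.
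\end{proof}

The term $\Sigma$ is easy to handle. Given a map $\Phi$ from $G$ to an $L^p$-space, set
$$\Lambda_\Phi(c,h)=\big(\Phi(c(z))-\Phi(o)\big)_{z\in H}\in\ell^p(H;L^p).$$
This map has the same Lipschitz constant as $\Phi$ and does not depend on $h$. If $G,H$ are groups and $\Phi$ is an orbit map, then so is $\Lambda_\Phi$: the copies of $G$ act coordinatewise and $H$ permutes the coordinates.

\subsection{Gauges}\label{section:Lifting}

\begin{definition}
A \emph{$p$-gauge} on $H$ consists of a $\sigma$-finite measure space $(\Omega,\nu)$ and of functions $u_\omega:H\to[0,\infty)$, depending measurably on $\omega\in\Omega$, such that
$$\int|u_\omega(h)-u_\omega(h')|^p\,d\nu(\omega)\le1\quad\text{for all adjacent }h,h'\in H.$$
We write $Z_\omega$ for the zero set of $u_\omega$. If $H$ is a group, the gauge is \emph{invariant} if $H$ acts on $\Omega$, preserving $\nu$, with $u_{g\omega}(gh)=u_\omega(h)$.
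\end{definition}

\begin{prop}\label{prop:Lift}
To every $p$-gauge $u$ one can associate a $1$-Lipschitz map $F_u$ from $G\wr H$ to an $L^p$-space, constant along the edges that modify a colour, such that
$$\|F_u(x)-F_u(x')\|^p\ge\int_{\{\omega\,:\,Z_\omega\cap A(x,x')\ne\emptyset\}}u_\omega(h)^p\,d\nu(\omega)$$
for all $x=(c,h)$ and $x'=(c',h')$. If $G,H$ are groups and $u$ is invariant, then $F_u$ is the orbit map of an affine isometric action.
\end{prop}

\begin{proof}
For $c\in G^{(H)}$, let $c^\omega$ be the colouring equal to $c$ on $Z_\omega$ and to $o$ elsewhere. Endow $\widehat\Omega=\{(\omega,e)\in\Omega\times G^{(H)}:e^\omega=e\}$ with the product of $\nu$ and the counting measure. Define a function $\widehat u(c,h)$ on $\widehat\Omega$ by
$$\widehat u(c,h)(\omega,e)=u_\omega(h)\,\one_{\{e=c^\omega\}}.$$
The fibre over $\omega$ contributes to $\|\widehat u(x)-\widehat u(x')\|^p$ the amount
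$$\begin{cases}|u_\omega(h)-u_\omega(h')|^p&\text{if $Z_\omega$ is disjoint from }c\Delta c',\\ u_\omega(h)^p+u_\omega(h')^p&\text{otherwise.}\end{cases}$$
If $c=c'$ and $h,h'$ are adjacent, the integral is at most $1$. If $h=h'$ and $c\Delta c'=\{h\}$, the amount vanishes in both cases. So $F_u(x)=\widehat u(x)-\widehat u(x_0)$, where $x_0$ is a base vertex, belongs to $L^p(\widehat\Omega)$ and defines a $1$-Lipschitz map. If $Z_\omega$ meets $c\Delta c'$ or contains $h$ or $h'$, the amount is at least $u_\omega(h)^p$. This proves the inequality.

In the invariant case, we have $Z_{g\omega}=gZ_\omega$, and the formula
$$(a,g)\cdot(\omega,e)=\big(g\omega,\ a^{g\omega}(\cdot)\,e(g^{-1}\cdot)\big)$$
defines a measure-preserving action of $G\wr H$ on $\widehat\Omega$. The induced action $\pi$ on functions satisfies $\widehat u(yx)=\pi(y)\widehat u(x)$. Taking $x_0=1$, the map $F_u$ is the orbit map of $0$ for the action $y\cdot\xi=\pi(y)\xi+F_u(y)$.
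\end{proof}

\section{Embeddings into $L^1$-spaces}

\subsection{Random walls}

In this subsection, we prove the upper bound of Theorem \ref{thm:Log} and deduce Theorem \ref{thm:One}.

\begin{lemma}\label{lem:Poisson}
Let $\Psi$ be a $1$-Lipschitz map from $H$ to an $L^1$-space, and let $t>0$. There exists a $1$-gauge $u$ such that, for all $x=(c,h)$, $x'$ and every $B\subset A(x,x')$ containing $h$,
$$\|F_u(x)-F_u(x')\|\ge\frac1{2t}\sum_{a\in B\setminus\{h\}}\Big(1-\sum_{b\in B\setminus\{a\}}e^{-t\|\Psi(a)-\Psi(b)\|}\Big).$$
\end{lemma}

\begin{proof}
As $H$ is countable, we may assume that the target is $L^1(W,m)$ with $m$ $\sigma$-finite. Say that $(w,s)\in W\times\mathbb R$ \emph{separates} $a,b\in H$ if exactly one of $\Psi(a)(w),\Psi(b)(w)$ exceeds $s$. The set of such pairs has measure $\|\Psi(a)-\Psi(b)\|$ for $m\otimes\mathrm{Leb}$. Sample a Poisson process of intensity $t\cdot m\otimes\mathrm{Leb}$, and put two vertices in the same \emph{cell} if no point of the process separates them. This is a random partition of $H$, in which $a,b$ share a cell with probability $e^{-t\|\Psi(a)-\Psi(b)\|}$.

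Let $\Omega$ be the set of pairs $\omega=(\text{partition},\text{cell }Z\text{ of the partition})$, where cells are indexed by their first vertex in a fixed enumeration of $H$. Let $\nu$ be $1/(2t)$ times the product of the law of the partition with the counting measure, and set $u_\omega=1-\one_Z$. For adjacent $h,h'$,
$$\int|u_\omega(h)-u_\omega(h')|\,d\nu=\frac1t\,\Pb(h,h'\text{ lie in distinct cells})\le\|\Psi(h)-\Psi(h')\|\le1.$$
So $u$ is a $1$-gauge. By Proposition \ref{prop:Lift}, $2t\|F_u(x)-F_u(x')\|$ is at least the expected number of cells that meet $A$ and avoid $h$. Each $a\in B\setminus\{h\}$ whose cell contains no other point of $B$ provides such a cell. A union bound concludes.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm:Log}]
Fix $D'>D_G(R)$ and $D>D_H(R)$, together with corresponding $1$-Lipschitz maps $\Phi$ on $G$ and $\Psi$ on $H$. Set $J=\lfloor\log_2R\rfloor$. For $0\le j\le J$, let $F_j$ be the map given by Lemma \ref{lem:Poisson} for $t_j=2^{-j}D\log(2R)$. The map
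$$F=\Lambda_\Phi\oplus\frac1{J+1}\bigoplus_{j=0}^JF_j$$
is $1$-Lipschitz, since along any edge either $\Lambda_\Phi$ or all the $F_j$ are constant.

Assume that $d(x,x')\le R$. Then $|B_j|-1\le R$, and distinct $a,b\in B_j$ satisfy $e^{-t_j\|\Psi(a)-\Psi(b)\|}\le1/(2R)$. Hence $\|F_j(x)-F_j(x')\|\ge(|B_j|-1)/(4t_j)$. By Lemma \ref{lem:Nets},
$$\|F(x)-F(x')\|\ge\frac\Sigma{D'}+\frac{\sum_j2^j(|B_j|-1)}{4(J+1)D\log(2R)}\ge\frac\Sigma{D'}+\frac T{16D\log_2^2(2R)}.$$
Since $d(x,x')=T+\Sigma$, the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:One}]
The inequality $\le$ holds because $G\wr H$ contains $G$ and $H$. Conversely, let $0<\beta<\min(\alpha_1(G),\alpha_1(H))$. Then $D_G(R)$ and $D_H(R)$ are $\lesssim R^{1-\beta}$, so $D_{G\wr H}(R)\lesssim R^{1-\beta}\log^2(2R)$. Let $F^{(j)}$ witness this bound for $R=2^j$. The map $F=\bigoplus_{j\ge0}(j+1)^{-2}F^{(j)}$ is Lipschitz. If $d=d(x,x')\ge1$, the summand $j=\lceil\log_2d\rceil$ gives $\|F(x)-F(x')\|\gtrsim d^\beta/\log^4(2d)$. Hence $\alpha_1(G\wr H)\ge\beta$.
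\end{proof}

\subsection{Both logarithms are necessary}

The second part of Theorem \ref{thm:Log} rests on a comparison between two kinds of random subsets of the Hamming cube $Q=\{0,1\}^n$. Let $U_1,\dots,U_n$ be independent and uniform in $[0,1]$, and set
$$\gamma(t)=(\one_{\{U_i\le t\}})_{i\le n},\qquad\Gamma=\gamma([0,1]).$$
Almost surely, $\Gamma$ is a geodesic of length $n$ starting at $0$.

For $k\ge0$, divide $[0,1]$ into $2^k$ equal intervals, called \emph{$k$-intervals}. Let $\mathcal F_k$ be the $\sigma$-algebra recording which $k$-interval contains each $U_i$. Given $\mathcal F_k$, the restrictions of $\gamma$ to the $k$-intervals are independent, and each is a time-rescaled copy of the same process in a face of $Q$.

A \emph{sample} of a $k$-interval $I$ is obtained as follows. Pick a time $\tau$ uniformly in $I$, redraw uniformly in $I$ those $U_i$ that belong to $I$, and take the position of the new path at time $\tau$. Fix an integer $K\ge3$ and set
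$$M=2^K,\qquad n=2^{3K+6}.$$
For $0\le k<K$, let $A_k\subset Q$ consist of $M$ samples of each $k$-interval, all the new random choices being independent. We will see that touring $A_k$ is about $M$ times longer than touring $\Gamma$. On the other hand:

\begin{prop}\label{prop:Hitting}
For every $S\subset Q$,
$$\sum_{k=0}^{K-1}\Pb(A_k\cap S\ne\emptyset)\le\Big(K\sqrt M+\frac{144M}{\log M}\Big)\,\Pb(\Gamma\cap S\ne\emptyset).$$
\end{prop}

We need a preliminary lemma, valid for every $n$. Its proof follows Gross's differentiation method \cite{Gross}.

\begin{lemma}\label{lem:Hyper}
Let $S\subset\{0,1\}^n$ and $\mu_t=\Pb(\gamma(t)\in S)$. For $0<s<t<1$,
$$\Pb(\gamma(s)\in S,\ \gamma(t)\in S)\le\sqrt{\mu_s\mu_t}\cdot\mu_t^{(t-s)/4}.$$
\end{lemma}

\begin{proof}
Fix $s$ and set $q=q(t)=2e^{t-s}$. We claim that, for every $f\ge0$,
\begin{equation}\label{eq:Hyper}
\big\|\E[f(\gamma(s))\mid\gamma(t)]\big\|_q\le\|f(\gamma(s))\|_2.
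\end{equation}
As $q\ge2$, Minkowski's inequality shows that \eqref{eq:Hyper} tensorises, so we may assume that $n=1$. We may also assume that $f>0$. The conditional expectation takes the values $y_0=f(0)$ and $y_1=(sf(1)+(t-s)f(0))/t$, so $dy_1/dt=(y_0-y_1)/t$. Set $w_i=y_i^{q/2}$ and $N=(1-t)w_0^2+tw_1^2$. Using $dq/dt=q$, we find
$$qN\,\frac d{dt}\Big(\frac{\log N}q\Big)=\mathcal E-\mathcal B,$$
where
$$\mathcal E=(1-t)w_0^2\log\frac{w_0^2}N+tw_1^2\log\frac{w_1^2}N,\qquad\mathcal B=y_0^q-y_1^q-qy_1^{q-1}(y_0-y_1).$$
From $\log z\le z-1$ and the Cauchy--Schwarz inequality $t(1-t)(w_0+w_1)^2\le N$, we get
$$\mathcal E\le t(1-t)(w_0^2-w_1^2)^2/N\le(w_0-w_1)^2.$$
By convexity of $y\mapsto y^{q/2}$,
$$\mathcal B-(w_0-w_1)^2=2w_1\Big(y_0^{q/2}-y_1^{q/2}-\frac q2\,y_1^{q/2-1}(y_0-y_1)\Big)\ge0.$$
So $N^{1/q}$ is non-increasing in $t\ge s$, which proves \eqref{eq:Hyper}. Taking $f=\one_S$ and applying H\"older's inequality bounds our probability by $\mu_s^{1/2}\mu_t^{1-1/q}$. Finally, $1-1/q\ge1/2+(t-s)/4$.
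\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Hitting}]
Let $L$ be the time spent by $\gamma$ in $S$, and let $L_I$ be the part of it spent during an interval $I$. Set $\eta=M^{-1/2}$, and write $\Pb_k,\E_k$ for conditioning on $\mathcal F_k$. Consider the event
$$\mathcal G_k=\{\Pb_k(\Gamma\cap S\ne\emptyset)\le\eta\}.$$
By Markov's inequality, its complement has probability at most $\sqrt M\,\Pb(\Gamma\cap S\ne\emptyset)$.

We now work on $\mathcal G_k$, where $\mu_t:=\Pb_k(\gamma(t)\in S)\le\eta$ for every $t$. If $s,t$ lie in the interior of the same $k$-interval $I$, Lemma \ref{lem:Hyper} gives
$$\Pb_k(\gamma(s)\in S,\ \gamma(t)\in S)\le\frac{\mu_s+\mu_t}2\,\eta^{2^k|t-s|/4}.$$
Integrating, we obtain
$$\E_k[L_I^2]\le\E_k[L_I]\int_{\mathbb R}\eta^{2^k|z|/4}\,dz=\frac{16\cdot2^{-k}}{\log M}\,\E_k[L_I].$$
The variables $L_I$ are conditionally independent, so
$$\E_k[L]\le2^{-k}\sum_I\Pb_k(L_I>0)\le-2^{-k}\log\Pb_k(L=0)\le2\eta\cdot2^{-k}\le\frac{2\cdot2^{-k}}{\log M}.$$
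Set $\lambda_k=36\cdot2^{-k}/\log M$. The last two estimates yield
$$\E_k[L^2]\le\sum_I\E_k[L_I^2]+\E_k[L]^2\le\frac{\lambda_k}2\,\E_k[L].$$
Hence $\E_k[L\one_{\{L>\lambda_k\}}]\le\E_k[L]/2$, that is, $\E_k[L]\le2\,\E_k[L\one_{\{L\le\lambda_k\}}]$. A sample of $I$ belongs to $S$ with conditional probability $2^k\E_k[L_I]$. Therefore, on $\mathcal G_k$,
$$\Pb_k(A_k\cap S\ne\emptyset)\le M2^k\,\E_k[L]\le\frac{72M}{\log M}\,\E_k\Big[\frac L{\lambda_k}\one_{\{L\le\lambda_k\}}\Big].$$
Since the $\lambda_k$ form a geometric sequence of ratio $1/2$, we have
$$\sum_k\frac L{\lambda_k}\one_{\{L\le\lambda_k\}}\le2\cdot\one_{\{L>0\}}\le2\cdot\one_{\{\Gamma\cap S\ne\emptyset\}}.$$
It remains to take expectations, sum over $k$, and add the probabilities of the complements of the $\mathcal G_k$.
\end{proof}

\begin{lemma}\label{lem:Spread}
For $0\le k<K$, the expected length of a shortest path in $Q$ visiting $A_k$ is at least $Mn/32$.
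\end{lemma}

\begin{proof}
Call a sample \emph{central} if its time lies in the middle half of its interval. Condition on all the times, and consider two central samples. The events that they differ at the various coordinates $i$ are independent and equally likely.

Suppose first that the samples come from the same interval, with relative times $s,t\in[1/4,3/4]$. Then each event has probability $2^{-k}(s+t-2st)\ge\frac382^{-k}$. Suppose next that they come from intervals $I<I'$. They differ at $i$ if $U_i\in I$ and the first has coordinate $0$, or if $U_i\in I'$ and the second has coordinate $1$. This has probability at least $\frac122^{-k}$.

In both cases their distance is binomial with mean at least $\frac38n2^{-k}$. By Chebyshev's inequality, it is smaller than $r:=n2^{-k}/4$ with probability at most $24\cdot2^k/n$. There are $M2^k$ samples, and $24M4^k/n\le1/2$. So the number $Y$ of central samples at distance $\ge r$ from all other central samples satisfies $\E Y\ge M2^k/4$. A path visiting $A_k$ has length at least $(Y-1)r$, and $\E[Y-1]\ge M2^k/8$ because $M\ge8$.
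\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm:Log}]
As $D_X(R)\ge1$, we may assume that $R$ is large. Take $K$ maximal such that $7n^3\le R$, so that $K\gtrsim\log R$. For $v\in Q$, let $\iota(v)\in\Z\wr\Z$ have colours $nv_1,\dots,nv_n$ at $1,\dots,n$ and position $0$. Then
$$n\,d(v,w)\le d(\iota(v),\iota(w))\le3n\,d(v,w).$$
Fix a neighbour $o'$ of $o$ in $G$. For $C\subset Q$, let $x_C\in G\wr(\Z\wr\Z)$ have colour $o'$ on $\iota(C)$, colour $o$ elsewhere, and position $\iota(0)$. The function $\ell(A)=d(x_A,x_\emptyset)$ is non-decreasing in $A$, and $d(x_{C\triangle A},x_C)=\ell(A)$. Using $|A_k|\le n$ and Lemma \ref{lem:Spread}, we have
\begin{equation}\label{eq:Lengths}
\ell(\Gamma)\le8n^2,\qquad\ell(A_k)\le7n^3\le R,\qquad\E\,\ell(A_k)\ge Mn^2/32.
\end{equation}

Let $F$ be a $1$-Lipschitz map to an $L^1$-space that contracts distances $\le R$ by a factor at most $D$. The square root of an $L^1$-metric is Hilbertian. So there is a map $\xi$ from the subsets of $Q$ to a Hilbert space such that $\|\xi(C)-\xi(C')\|^2=\|F(x_C)-F(x_{C'})\|$. Expand $\xi(C)=\sum_{S\subset Q}(-1)^{|S\cap C|}\,\widehat\xi(S)$ and set $m_S=4\|\widehat\xi(S)\|^2$. Averaging over all $C\subset Q$, Parseval's identity gives
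$$\psi_0(A):=\E_C\|F(x_{C\triangle A})-F(x_C)\|=\sum_{S\,:\,|S\cap A|\text{ odd}}m_S.$$
Set $\psi(A)=\sum_{S\,:\,S\cap A\ne\emptyset}m_S$. Then $\psi(A)\ge\psi_0(A)\ge\ell(A)/D$ when $\ell(A)\le R$. Moreover, $\psi(A)$ is twice the average of $\psi_0$ over the subsets of $A$, so $\psi(A)\le2\ell(A)$. Multiply the inequality of Proposition \ref{prop:Hitting} by $m_S$ and sum over $S$. Together with \eqref{eq:Lengths}, this gives
$$\frac{KMn^2}{32D}\le\sum_{k=0}^{K-1}\E\,\psi(A_k)\lesssim\frac MK\,\E\,\psi(\Gamma)\le\frac{16Mn^2}K.$$
Therefore $D\gtrsim K^2\gtrsim\log^2R$.
\end{proof}

\section{Embeddings and actions on $L^p$-spaces}

\subsection{Smoothing the cells}

Our goal in this subsection is the lower bound of Theorem \ref{thm:Lp}.

\begin{prop}\label{prop:Lower}
Let $1\le p\le2$. For all graphs $G,H$, we have $\alpha_p(G\wr H)\ge\min(\alpha_p(G),\alpha_p(H),1/p)$. If $G,H$ are finitely generated groups, the same holds for $\alpha_p^\#$.
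\end{prop}

Indicator functions of cells vary too abruptly when $p>1$. We replace them with bump functions.

\begin{lemma}\label{lem:Bumps}
Let $1\le p\le2$ and let $\Psi$ be a Lipschitz map from $H$ to an $L^p$-space. For every real $r\ge1$ and every integer $k\ge1$, there exists a $p$-gauge $u$ with the following property. Let $x=(c,h)$, let $B\subset A(x,x')$ contain $h$, and assume that $|B|-1\le\frac12(3/2)^k$ and that $\|\Psi(a)-\Psi(b)\|\ge2r$ for all distinct $a,b\in B$. Then
$$\|F_u(x)-F_u(x')\|\gtrsim\frac{r\,(|B|-1)^{1/p}}{k^2\log(2r)}.$$
If $H$ is a group and $\Psi$ is an orbit map, then $u$ is invariant.
\end{lemma}

\begin{proof}
Set $\mathbb T=\mathbb R/2\pi\Z$. By Schoenberg's theorem, $\xi\mapsto e^{-\|\xi\|^p}$ is positive definite on $L^p$. The indicator function of a subgroup is positive definite as well. So Bochner's theorem provides a random map $\theta:H\to\mathbb T$ such that
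$$\E\exp\Big(i\sum_zn_z\theta(z)\Big)=\one_{\{\sum_zn_z=0\}}\exp\Big(-r^{-p}\Big\|\sum_zn_z\Psi(z)\Big\|^p\Big)$$
for every finitely supported family of integers $(n_z)_{z\in H}$. If $\Psi$ is an orbit map, the right-hand side is invariant under translation by $H$, and so is the law of $\theta$.

Fix $a,b\in H$ and set $\sigma=\|\Psi(a)-\Psi(b)\|/r$. The formula shows that $\theta(a)$ is uniform and independent of $\theta(b)-\theta(a)$. It also shows that this difference is distributed as $\sigma X$ modulo $2\pi$, where $X$ has characteristic function $e^{-|s|^p}$. We use two consequences.
\begin{itemize}
\item[(i)] If $\sigma\ge2$, the density of $\theta(b)-\theta(a)$ with respect to the uniform probability is at most $1+2\sum_{m\ge1}e^{-2m}<4/3$.
\item[(ii)] If $a,b$ are adjacent, then $\sigma\lesssim1/r$. The standard tail bound $\Pb(|X|>s)\lesssim s^{-p}$ then gives $\E\min(1,\sigma|X|)^p\lesssim r^{-p}\log(2r)$.
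\end{itemize}

Let $\phi:\mathbb T\to[0,1]$ be a $2k$-Lipschitz function that equals $1$ exactly on an arc of probability $1/4$ and vanishes outside a concentric arc of probability $(1+1/k)/4\le1/2$. Let $\omega=(\theta_1,\dots,\theta_k)$ consist of independent copies of $\theta$, and let $\nu$ be $4^k$ times the law of $\omega$. Set
$$v_\omega(z)=\prod_{i=1}^k\phi(\theta_i(z)).$$
For adjacent $a,b$, write $v(a)-v(b)$ as a telescoping sum of $k$ products. By independence and (ii), the $p$-th power of each product has integral at most
$$4^k\Big(\frac{1+1/k}4\Big)^{k-1}\E\big|\phi(\theta(a))-\phi(\theta(b))\big|^p\lesssim k^pr^{-p}\log(2r).$$
Thus $\|v(a)-v(b)\|_{L^p(\nu)}\le Ck^2\log(2r)/r$ for some constant $C$, and
$$u_\omega=\frac r{Ck^2\log(2r)}\,(1-v_\omega)$$
is a $p$-gauge. It is invariant when $\Psi$ is an orbit map.

We have $\nu(v(a)=1)=1$ for every $a$. For distinct $a,b\in B$, property (i) gives $\nu(v(a)=1,\ v(b)>0)\le(2/3)^k$. So each of the sets
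$$\{v(a)=1\text{ and }v(b)=0\text{ for all }b\in B\setminus\{a\}\},\qquad a\in B\setminus\{h\},$$
has measure at least $1/2$. These sets are disjoint. On each of them, $Z_\omega$ meets $A$ and $v_\omega(h)=0$. Proposition \ref{prop:Lift} concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Lower}]
Let $0<\beta<\min(\alpha_p(G),\alpha_p(H),1/p)$. Choose maps $\Phi$ on $G$ and $\Psi$ on $H$ of compression $\ge\beta$, scaled so that $\|\Psi(a)-\Psi(b)\|\ge2d(a,b)^\beta$. Let $F_{j,k}$ be the map given by Lemma \ref{lem:Bumps} for $r=2^{j\beta}$ and $k$. Then
$$F=\Lambda_\Phi\oplus\bigoplus_{j\ge0,\ k\ge1}\frac{F_{j,k}}{(j+1)^2k^2}$$
is Lipschitz. Since $\beta p\le1$,
$$\|\Lambda_\Phi(x)-\Lambda_\Phi(x')\|\gtrsim\Big(\sum_zd(c(z),c'(z))^{\beta p}\Big)^{1/p}\ge\Sigma^\beta.$$
If $T\ge1$, Lemma \ref{lem:Nets} provides $j\le\log_2T$ with $2^j(|B_j|-1)\ge T/(4\log_2(2T))$. Lemma \ref{lem:Bumps} applies to $B_j$ with $k=\lceil\log_{3/2}(2T)\rceil$, and gives
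$$\|F(x)-F(x')\|\gtrsim\frac{2^{j\beta}(|B_j|-1)^{1/p}}{\log^7(2T)}\gtrsim\frac{T^\beta}{\log^8(2T)}.$$
Hence $\alpha_p(G\wr H)\ge\beta$. If $\Phi$ and $\Psi$ are orbit maps, then so is each summand of $F$, and therefore so is $F$.
\end{proof}

\subsection{The obstruction at $1/p$}

Let $1<p<\infty$ and $s=\min(p,2)$. For a random vector $Y$ in an $L^p$-space, write $\|Y\|_*=(\E\|Y\|^p)^{1/p}$. Burkholder's inequality implies that martingale differences $Y_i$ satisfy
\begin{equation}\label{eq:Martingale}
\Big\|\sum_iY_i\Big\|_*\le C_p\Big(\sum_i\|Y_i\|_*^s\Big)^{1/s}.
\end{equation}
In particular, if $f$ is a function of $N$ independent variables and modifying one variable moves $f$ by at most $\rho$, then
\begin{equation}\label{eq:Concentration}
\|f-\E f\|_*\le C_p\,\rho N^{1/s}.
\end{equation}
The next lemma combines \cite{NP11} with an argument of \cite{AGS}.

\begin{lemma}\label{lem:Upper}
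Let $G$ be a graph with at least one edge and $H$ a finitely generated group that is not virtually cyclic. Then $\alpha_p(G\wr H)\le\max(1/p,1/2)$ for every $p\ge1$.
\end{lemma}

\begin{proof}
We may assume that $p>1$. As $G\wr H$ contains $\Z_2\wr H$ isometrically, we may also assume that $G=\Z_2$. If $H$ has polynomial growth, this growth is at least quadratic by Gromov's theorem. For such groups, Naor and Peres \cite{NP11} prove that $\alpha_p(\Z_2\wr H)=\max(1/p,1/2)$.

Otherwise, the size $N$ of the ball of radius $R$ satisfies $\log R/\log N\to0$ along some sequence of radii. Let $F$ have compression $\ge\beta$, and let $c$ be a uniformly random colouring of this ball. Switching one lamp moves $(c,1)$ by at most $2R+1$, and switching all of them moves it by at least $N$. By \eqref{eq:Concentration}, $N^\beta\lesssim RN^{1/s}$. Hence $\beta\le1/s$.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:Lp}, inequality \eqref{eq:Large} and Corollary \ref{cor:Iterated}]
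The lower bounds in the theorem are Proposition \ref{prop:Lower}. The upper bounds follow by restricting to $G$ and $H$, and from Lemma \ref{lem:Upper} together with $\alpha_p^\#\le\alpha_p$. Since Hilbert spaces embed isometrically in $L^p$-spaces, we have $\alpha_p\ge\alpha_2$, and \eqref{eq:Large} follows. Finally, Proposition \ref{prop:Lower} gives $\alpha_p(W_k)\ge1/p$ for $p\le2$ by induction on $k$, hence $\alpha_p(W_k)\ge1/2$ for $p>2$. Lemma \ref{lem:Upper} gives the reverse inequalities when $k\ge2$.
\end{proof}

\subsection{Virtually cyclic bases}

\begin{proof}[Proof of Theorem \ref{thm:Cyclic}]
If $\Z$ has index $m$ in $H$, then $G^m\wr\Z$ has finite index in $G\wr H$, and $\alpha_p(G^m)=\alpha_p(G)$. So we may assume that $H=\Z$.

We first recall the lower bound. For $\alpha\le1/p$, it is Proposition \ref{prop:Lower}. Otherwise, fix $1/p<\beta<\alpha$ and $1/p<\tau<1$. Up to a constant factor, the functions $h\mapsto\max(0,\pm(h-z))^{\tau-1/p}$, indexed by $z\in\Z$ and by the sign, form a $p$-gauge $u$ for the counting measure. Proposition \ref{prop:Lift} gives
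$$\|F_u(x)-F_u(x')\|\gtrsim\max_{a\in A}|h-a|^\tau\gtrsim T^\tau.$$
If $\Phi$ has compression $\ge\beta$, H\"older's inequality gives $\|\Lambda_\Phi(x)-\Lambda_\Phi(x')\|\gtrsim(T+1)^{1/p-\beta}\Sigma^\beta$. So the distance $\delta$ between the images of $x\ne x'$ under $F_u\oplus\Lambda_\Phi$ satisfies $T+1\lesssim\delta^{1/\tau}$ and $\Sigma^\beta\lesssim\delta^{1+(\beta-1/p)/\tau}$. Letting $\tau\to1$ and $\beta\to\alpha$ proves the lower bound.

For the upper bound, we already know that $\alpha_p(G\wr\Z)\le\alpha$. Let $F$ be $1$-Lipschitz with $\|F(x)-F(x')\|\ge\kappa\,d(x,x')^a$, where $0<a<1$. It suffices to prove that
$$\alpha\ge\beta:=\frac{a(1-1/p)}{1-a},$$
since this rearranges to $a\le\alpha/(\alpha+1-1/p)$.

Fix a large $r$ and set $n=\lfloor(\kappa r^a/4)^{1/(1-a)}\rfloor$, so that $\kappa(nr)^a\ge4n$. Let $P$ be a finite set of pairs $(g^+,g^-)\in G^2$ with $d(g^+,g^-)\ge r$, and let $\pi$ be a probability on $P$. Independently draw $n$ pairs $(g_i^+,g_i^-)$ according to $\pi$ and $n$ uniform signs $\epsilon_i$. Let $c$ be the colouring supported in $\{1,\dots,n\}$ with $c(i)=g_i^{\epsilon_i}$, and set $F_i=F(c,i)$. Write $\E_i$ for conditioning on all the pairs and on $\epsilon_1,\dots,\epsilon_i$. Then
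\begin{equation}\label{eq:Parts}
F_n-\E_0F_1=\sum_{i=1}^n(\E_i-\E_{i-1})F_i+\sum_{i=1}^{n-1}\E_i(F_{i+1}-F_i).
\end{equation}
The second sum has norm at most $n$.

To bound the first sum, let $\Phi_\pi(g)$ be the random vector $F(c_{i,g},i)$, where $i$ is uniform in $\{1,\dots,n\}$ and $c_{i,g}$ is $c$ with its $i$-th colour replaced by $g$. For the norm $\|\cdot\|_*$, this is a $1$-Lipschitz map from $G$ to an $L^p$-space. Set
$$V_\pi^p=\int\|\Phi_\pi(g^+)-\Phi_\pi(g^-)\|_*^p\,d\pi.$$
The vector $(\E_i-\E_{i-1})F_i$ is half the conditional expectation of the change in $F_i$ caused by reversing $\epsilon_i$. Hence $\sum_i\|(\E_i-\E_{i-1})F_i\|_*^p\le nV_\pi^p$.

Reversing all the signs preserves the distribution, fixes $\E_0F_1$, and moves $F_n$ by at least $\kappa(nr)^a$. So the left-hand side of \eqref{eq:Parts} has $\|\cdot\|_*$-norm at least $2n$. By \eqref{eq:Martingale}, $2n\le C_pn^{1/p}V_\pi+n$. Thus $V_\pi\gtrsim n^{1-1/p}\gtrsim r^\beta$, uniformly in $P$ and $\pi$.

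As $\Phi$ ranges over the $1$-Lipschitz maps from $G$ to $L^p$-spaces, the vectors $(\|\Phi(g^+)-\Phi(g^-)\|^p)_{(g^+,g^-)\in P}$ form a bounded convex set, as one sees by taking weighted direct sums. By the minimax theorem, a single such $\Phi$ separates all the pairs of $P$ by $\gtrsim r^\beta$. An ultraproduct of $L^p$-spaces is an $L^p$-space, so some $1$-Lipschitz map $\Phi_r$ does the same for all pairs at distance $\ge r$. Sum the maps $j^{-2}\Phi_{2^j}$ over large $j$, and add $g\mapsto\one_{\{g\}}\in\ell^p(G)$ to handle bounded distances. This gives a Lipschitz map whose compression is at least any given number smaller than $\beta$. As $G$ is infinite, this forces $\beta\le1$, and we conclude that $\alpha\ge\beta$.
\end{proof}

\subsection{A word about $p>2$}

We use the sharp metric $X_p$ inequality of Naor \cite{Naor}. Let $p\ge2$, $1\le k\le N$ and $m\ge\sqrt{N/k}$, with $k,m,N$ integers. Then every $g:\Z_{8m}^N\to L^p$ satisfies
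\begin{equation}\label{eq:Xp}
\frac{\|g(y+4m\epsilon_S)-g(y)\|_*^p}{m^p}\lesssim\frac kN\sum_{j=1}^N\|g(y+e_j)-g(y)\|_*^p+\Big(\frac kN\Big)^{p/2}\|g(y+\epsilon)-g(y)\|_*^p.
\end{equation}
Here $y\in\Z_{8m}^N$, $\epsilon\in\{\pm1\}^N$ and the $k$-element set $S\subset\{1,\dots,N\}$ are independent and uniform, and $\epsilon_S=\sum_{j\in S}\epsilon_je_j$. We combine it with a smoothing argument in the spirit of \cite{MN}.

\begin{proof}[Proof of Theorem \ref{thm:Failure}]
The equality $\alpha_p(\Z\wr\mathbb F_2)=1/2$ follows from \eqref{eq:Large}, since $\alpha_2(\mathbb F_2)=1$. Let the vertices of $G$ be the finitely supported rational sequences, two of them being adjacent when their $\ell^p$-distance is at most $1$. Then $d(v,w)=\lceil\|v-w\|_p\rceil$, so $v\mapsto(v,\one_{\{v\}})\in\ell^p\oplus\ell^p(G)$ is biLipschitz and $\alpha_p(G)=1$.

Let $F$ be a $1$-Lipschitz map from $G\wr\mathbb F_2$ to an $L^p$-space, of compression $\ge\beta$. Fix a large $n$, set $m=\lceil\sqrt n\rceil$, and choose a rational $\lambda\in[\frac12n^{-1/p},n^{-1/p}]$. Let $\sigma:\Z_{16m}\to\Z^2$ run along the boundary of a square of side $4m$, and define $\iota:\Z_{16m}^n\to G$ by
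$$\iota(t)=\lambda\,(\sigma(t_1),\dots,\sigma(t_n),0,0,\dots).$$
Changing every $t_i$ by at most $1$ moves $\iota(t)$ by at most $1$. Adding $8m$ to a non-empty set of coordinates moves it by at least $4m\lambda$.

Choose distinct $z_1,\dots,z_n\in\mathbb F_2$ of length $\lesssim\log n$. For an $n\times n$ matrix $x$ over $\Z_{16m}$, let $c_x$ give to $z_i$ the colour $\iota(\text{$i$-th row of }x)$, and set $f(x)=F(c_x,1)$. Changing the entries of one row by at most $2$ moves $f$ by at most some $\rho\lesssim\log n$. Let $\delta$ be a uniform matrix of signs and set $\bar f(x)=\E f(x+\delta)$. Applying \eqref{eq:Concentration} to the rows of $\delta$ gives, for every $x$,
\begin{equation}\label{eq:Smooth}
\|f(x+\delta)-\bar f(x)\|_*\lesssim\rho\sqrt n.
\end{equation}

We apply \eqref{eq:Xp} to $g(y)=\bar f(2y)$, with $N=n^2$ and $k=n$. By \eqref{eq:Smooth}, both $g(y)$ and $g(y+\epsilon)$ lie within $\lesssim\rho\sqrt n$ of $f(2y+\epsilon)$ for $\|\cdot\|_*$. So the last term of \eqref{eq:Xp} is $\lesssim\rho^p$.

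For the other term, set $\partial_j(x)=\E[\delta_jf(x+\delta)]$, so that $\bar f(x+2e_j)-\bar f(x)=\partial_j(x+2e_j)+\partial_j(x)$. Fix a row, and let $\delta'$ be $\delta$ with this row replaced by zeros. For $j$ in this row, $\partial_j(x)=\E[\delta_j(f(x+\delta)-f(x+\delta'))]$. Bessel's and Jensen's inequalities give, pointwise in the underlying measure space,
$$\sum_{j\in\text{row}}|\partial_j(x)|^p\le\Big(\sum_{j\in\text{row}}|\partial_j(x)|^2\Big)^{p/2}\le\E|f(x+\delta)-f(x+\delta')|^p.$$
Integrating and summing over the rows, we get $\sum_j\|\partial_j(x)\|^p\le n\rho^p$. So the first term on the right of \eqref{eq:Xp} is also $\lesssim\rho^p$. Using \eqref{eq:Smooth} again, we conclude that
$$\|f(2y+\delta+8m\epsilon_S)-f(2y+\delta)\|_*\lesssim\sqrt n\log n.$$

The set $S$ misses a given row with probability at most $1/e$, so it meets at least $n/2$ rows with probability at least $1/5$. In that case, the two vertices of $G\wr\mathbb F_2$ being compared are at distance at least $2nm\lambda\ge n^{3/2-1/p}$. Hence $n^{\beta(3/2-1/p)}\lesssim\sqrt n\log n$. Letting $n\to\infty$ gives $\beta\le p/(3p-2)$.
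\end{proof}

\end{document}
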